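\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}{Definition}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\OO}{{\mathcal O}}

\begin{document}

\title[Curves with at most three empty ovals]{Rigid isotopy classification of real plane curves with at most three empty ovals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The rigid isotopy classes of nonsingular real plane curves with at most three empty ovals are listed in all degrees. Already for a pseudo-line with three empty ovals, the number of classes is unbounded as the degree grows. Its growth is governed by the Markoff--Hurwitz exponent.
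\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Two nonsingular real plane curves of degree $d$ are {\em rigidly isotopic} if they belong to one component of the complement of the discriminant. Listing these components is Rokhlin's refinement \cite{Ro} of Hilbert's sixteenth problem. The answer is classical for $d\le4$, is due to Kharlamov \cite{Kh} and Nikulin \cite{Ni} for $d=5,6$, and is unknown for $d=7$. In all degrees, the empty curves form one class by convexity, and so do the curves with a nest of maximal depth \cite{Nu}. Marin \cite{Mar} and Fiedler \cite{Fi} found curves of degree seven that are distinguished only by the position of their ovals relative to the lines through three of them. Whether curves with few ovals are determined by their topology is discussed in \cite{Ga}. For recent work on curves of small degree relative to three lines, see \cite{Mal}, \cite{Or}.

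We solve the problem in every degree for curves with at most three empty ovals and any number of non-empty ones. The answer shows that there is no stable range: the number of classes with a given topology cannot be bounded in terms of the number of ovals. For a pseudo-line with three empty ovals, the total number of classes in degrees up to $D$ has order $D^\beta$, where $2.430<\beta<2.477$.

Our starting point is Vassiliev's classification of Morse perturbations of parabolic singularities, completed in \cite{VJ}. There a combinatorial invariant is defined, realized, and proved complete up to a reflection. The last step rests on the covering property of the Lyashko--Looijenga map, which is not available beyond parabolic singularities. We carry out the same three steps for the discriminant in arbitrary degree. Our classes can also be viewed as the connected families of real homogeneous isolated singularities in three variables, $d=3$ being the parabolic case $P_8$.

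\subsection{Main objects and definitions}
Let $V_d$ be the space of real forms of degree $d$ in $x,y,z$. A {\em curve} is a nonzero form up to a factor. Let $\Sigma\subset V_d$ consist of the forms with a real singular point. Forms with imaginary singular points have codimension at least two, so they can be ignored when counting components of $V_d\setminus\Sigma$.

The real part of a curve outside $\Sigma$ consists of {\em ovals} and, for odd $d$, one {\em pseudo-line}. Its isotopy type in $\R P^2$ is the {\em real scheme}. An oval is {\em empty} if it surrounds no other oval.

Let $P$ consist of the points $a=(1:0:0)$, $b=(0:1:0)$, $c=(0:0:1)$. The three {\em axes} $ab,bc,ca$ cut $\R P^2$ into four triangles with six edges. We label the triangles by their sign vectors, that is, by the group $\Z_2^3/(1,1,1)=\{0,x,y,z\}$. Crossing the axis $x=0$ adds $x$ to the label, and similarly for $y$ and $z$.

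\begin{definition}\rm
A {\em marked curve} is a curve outside $\Sigma$ that misses $P$ and each of whose ovals surrounds a point of $P$. A {\em marked class} is a connected component of the space of marked curves of degree $d$.
\end{definition}

Any curve with at most three empty ovals becomes marked after a projective transformation. This does not change its rigid isotopy class, since $PGL_3(\R)$ is connected.

\subsection{Adjoint deformations}
Our substitute for the Lyashko--Looijenga covering is Proposition \ref{flex}. It says that, as long as no oval collapses, a curve in the closure of a class can be moved within this closure in any adjoint direction, however singular the curve is. This extends Brusotti's theorem \cite{Br} on the independent smoothing of nodes.

Several other ideas are borrowed. Splitting off lines goes back to Harris \cite{Ha}. An extremal argument with fixed points on three lines was used for Harnack curves in \cite{KO}. Our sums over smoothings are modelled on the symbols of Vassiliev invariants and on the Kauffman bracket, and the relations in \S\ref{algebra} are versions of the trace identities for $SL_2$. The B\'ezout argument in \S\ref{last} is of the Marin--Fiedler kind; a similar one, for three local minima, separates two classes in \cite{VJ}.

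\section{Invariants of rigid isotopy classes}

\subsection{The multicurve invariant}
A {\em multicurve} is an isotopy class of compact one-dimensional submanifolds of $\R P^2\setminus P$ without boundary and without contractible components. Every marked class defines a multicurve.

We recall the theory of normal curves. A multicurve has a {\em normal} representative, all of whose arcs in each triangle cut off corners. This representative minimizes the number of intersections with every edge. These six numbers (the {\em weights}) determine the multicurve. They also determine linearly the numbers of arcs at the twelve corners, and all weights for which these numbers are non-negative integers occur.

Let $\ell_v$ be the class of a line missing the closed triangle $v$, and let $\zeta_p$ be that of a small circle around $p\in P$. Each corner is cut by exactly one $\ell_v$ and one $\zeta_p$, and each pair $(v,p)$ occurs once. So the weight vector $\sum n_v\ell_v+\sum r_p\zeta_p$ has corner numbers $n_v+r_p$. In particular, these seven vectors satisfy only one relation and span $\R^6$. Therefore the multicurves are in one-to-one correspondence with the pairs
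\begin{equation}\label{pairs}
(n,r)\in\Z_{\ge0}^4\times\Z_{\ge0}^3,\qquad \min_v n_v=0 .
\end{equation}
We denote them by $\lambda(n,r)$ and put $|n|=\sum n_v$, $|r|=\sum r_p$. The multicurve $\lambda(n,r)$ has exactly $r_p$ components of class $\zeta_p$. Its minimal number of intersections with the axis $pq$ is $|n|+2r_p+2r_q$.

The group $S_4$ of signed permutations of $x,y,z$ modulo $\pm1$ permutes the four triangles and the three points, and so acts on the pairs (\ref{pairs}).

\subsection{The real scheme of a multicurve}
By symmetry, let $n_0=0$. Write $\lambda(n,0)=[n_a,n_b,n_c]$, where $n_a,n_b,n_c$ are the corner numbers in the triangle $0$. They are the other three entries of $n$.

\begin{proposition}\label{scheme}
If $n_c\le n_a,n_b$, then a homeomorphism of $\R P^2$ fixing $a,b,c$ takes $[n_a,n_b,n_c]$ to $[n_b-n_c,\,n_a-n_c,\,n_c]$. The multicurve $[n_a,n_b,0]$ consists of $\min(n_a,n_b)$ ovals around $a$ and $b$ only, $\lfloor|n_a-n_b|/2\rfloor$ ovals around all of $P$, and a pseudo-line if $n_a+n_b$ is odd.
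\end{proposition}

\noindent{\it Proof.}
The complement of the triangle $0$ is a M\"obius band. As $n_0=0$, the curve crosses it in $|n|$ parallel essential arcs. So it can be drawn in a disc with antipodal boundary points identified, as three nested families of $n_a,n_b,n_c$ arcs around $a,b,c$. If $n_c=0$, these are $|n|$ parallel chords, and the $j$-th is joined to the $(|n|+1-j)$-th. This gives the second statement.

In general, pull $c$ and its $n_c$ arcs through the boundary. They re-enter at the antipodal point, which is separated from $a$ by $n_b$ of the remaining chords and from $b$ by $n_a$ of them. They join the $2n_c$ nearest chords in nested pairs around $c$. This gives the first statement. \hfill$\Box$

\section{Enumeration of rigid isotopy classes}

\subsection{}
The first theorem says that the multicurve is a complete invariant of marked classes, and that B\'ezout's theorem is the only restriction on it.

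\begin{theorem}\label{marked}
The multicurve $\lambda(n,r)$ is realized by a marked curve of degree $d$ if and only if
\begin{equation}\label{bez}
|n|\equiv d \pmod 2,\qquad |n|+2r_p+2r_q\le d\quad\mbox{for all }p\ne q .
\end{equation}
In this case it is realized by exactly one marked class.
\end{theorem}

Call a curve {\em standard} if it is a small perturbation of a product of conics with disjoint non-empty real parts, a line disjoint from these parts if $d$ is odd, and a positive form. Standard curves with equal degrees and real schemes are rigidly isotopic, because each conic can be shrunk together with its contents and then moved freely in its region.

\begin{theorem}\label{main}
The rigid isotopy classes of nonsingular real curves of degree $d$ with at most three empty ovals are the following, and all of them are distinct:
\begin{itemize}
\item one standard class for each real scheme with at most $d/2$ ovals, at most three of which are empty, and with a pseudo-line exactly when $d$ is odd;
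\item one {\em locked} class for each $S_4$-orbit of pairs $(\ref{pairs})$ satisfying $(\ref{bez})$ and $|n|+2|r|>d$. It contains the marked curves with multicurve $\lambda(n,r)$.
\end{itemize}
Every locked curve has three empty ovals, and no line passes through the interiors of all three.
\end{theorem}

Thus a curve with at most two empty ovals is determined by its degree and real scheme. The schemes of locked classes are computed by Proposition \ref{scheme}.

Start from the triple $(1,1,1)$ and repeatedly add one of its entries to both of the others. Let $\nu(m)$ be the number of unordered triples with sum $m$ obtained in this way.

\begin{theorem}\label{count}
For odd $d\ge7$, the curves of degree $d$ consisting of a pseudo-line and three empty ovals form exactly $N(d)=1+\nu(d-4)$ rigid isotopy classes. There are $c_1,c_2>0$ such that
$$c_1D^\beta\le\sum_{7\le d\le D,\ d\ {\rm odd}}N(d)\le c_2D^\beta\qquad(D\ge7),$$
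where $\beta\in(2.430,\,2.477)$ is Baragar's exponent of the Markoff--Hurwitz equation $x_1^2+x_2^2+x_3^2+x_4^2=x_1x_2x_3x_4$. In particular, $N(d)$ is unbounded.
\end{theorem}

\begin{table}[h]
\caption{A pseudo-line and three empty ovals}
\begin{tabular}{|c|c|c|c|c|c|c|c|c|c|}
\hline
$d$ & 7&9&11&13&15&17&19&21&23\\ \hline
$N(d)$ & 2&2&2&3&2&4&3&5&3\\ \hline
\end{tabular}
\end{table}

\begin{example}\rm
For $d=6$ there are three locked classes: $r=(1,1,1)$ with $n=(2,0,0,0)$ or $(1,1,0,0)$, and $r=(2,1,1)$ with $n=0$. They give each scheme with four ovals, exactly three of them empty, once. This agrees with \cite{Ni}.
\end{example}

\subsection{On the proofs}
The main difficulty is the following estimate.

\begin{proposition}\label{upper}
The number of marked classes of degree $d$ with non-empty real part is at most the number of nonzero pairs $(\ref{pairs})$ satisfying $(\ref{bez})$.
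\end{proposition}

It is proved in \S\S\ref{tools}--\ref{proofupper}. In \S\ref{real} we realize all these pairs. Since the empty curves form one class, Theorem \ref{marked} follows. Theorems \ref{main} and \ref{count} are deduced in \S\ref{last}.

\section{Adjoint deformations and symbols}\label{tools}

\subsection{Adjoint forms}
Let $F\in V_d$ be reduced. Let $J_F$ be the ideal sheaf on $\C P^2$ of functions whose restrictions to the curve lie in its conductor, and let $Z(F)$ be the corresponding finite scheme. Its length is $\delta(F)$. The Poincar\'e residue gives an exact sequence
$$0\to\OO(k-d)\to J_F(k)\to K(k-d+3)\to0,$$
where $K$ is the direct image of the canonical sheaf of the normalization. Its cohomology sequence gives (A1) below, and Castelnuovo--Mumford regularity then gives (A2).
\begin{itemize}
\item[(A1)] $Z(F)$ imposes independent conditions on forms of degree $\ge d-2$, and of degree $\ge d-3$ if $F$ is irreducible over $\C$.
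\item[(A2)] $J_F(d-1)$ is globally generated. So is $J_F(d-2)$ if $F$ is irreducible and $d\ge2$.
\end{itemize}
Let $Z_\R(F)$ be the part of $Z(F)$ supported at real points, and let $A(F)\subset V_d$ be the space of forms vanishing on $Z_\R(F)$.

The equisingularity ideal $I^{es}\subset J_F$ contains the tangent vectors to all deformations with constant topological types of singularities. At a simple singularity it is the Tjurina ideal. See \cite{DH} and \cite[\S II.2]{GLS}. Let $\varepsilon(F)$ be the total length of $J_F/I^{es}$.

\begin{lemma}\label{excess}
$(a)$ $\varepsilon(F)=0$ if and only if $F$ is nodal; $\varepsilon(F)=1$ if and only if $F$ has one point of type $A_2$, $A_3$ or $D_4$ and otherwise only nodes.

$(b)$ If $\varepsilon(F)\le1$, then $V_d$ is a joint versal deformation of all singular points of $F$.

$(c)$ The forms with the same topological types of singularities as $F$ make up a set of dimension at most $h^0(J_F(d))-\min(\varepsilon(F),2)$.
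\end{lemma}

\noindent{\it Proof.}
At a singular point, $I^{es}$ has colength $\sum m_i(m_i+1)/2-f-1$, where $m_i$ are the multiplicities at the essential infinitely near points and $f$ is the number of free ones \cite{GLS}. Hence the point contributes $\sum(m_i-1)+s-1$ to $\varepsilon$, where $s$ is the number of satellite points. This gives $(a)$.

The space $H^0(J_F(d))$ maps onto any quotient of $J_F$ of length at most two. Indeed, by (A2) the image of $H^0(J_F(d-1))$ generates this quotient as a module. If the image is a proper subspace, then multiplication by affine coordinates enlarges it. This gives $(c)$ and, together with (A1), also $(b)$. \hfill$\Box$

\begin{lemma}\label{lsc}
If reduced forms $F_i$ tend to a reduced form $F$, then every limit of the schemes $Z_\R(F_i)$ is a subscheme of $Z_\R(F)$. Every element of $A(F)$ is the value at $F$ of a continuous vector field $w$ on the set of reduced forms with $w(F')\in A(F')$ for all $F'$.
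\end{lemma}

\noindent{\it Proof.}
Let $F_s$ be an analytic arc of reduced forms, extended to a complex disc. By semistable reduction, after a base change the normalizations of the curves $F_s$, $s\ne0$, extend to a family $\mathcal D$ of nodal, possibly disconnected curves $D_s$ mapping onto the curves $F_s$. The fibre $D_0$ consists of contracted components and components birational to those of $F_0$. Let $\omega$ be the relative dualizing sheaf. By the trace map and the Poincar\'e residue,
\begin{itemize}
\item[$(*)$] a section of $\omega(2)$ on $\mathcal D$ defines forms of degree $d-1$ that depend holomorphically on $s$, including $s=0$, and vanish on $Z(F_s)$ for $s\ne0$.
\end{itemize}
A form $G\in H^0(J_{F_0}(d-1))$ gives a section of $\omega(2)$ on $D_0$, equal to zero on the contracted components. This section extends to $\mathcal D$, since $H^1(D_0,\omega(2))=H^0(D_0,\OO(-2))^*=0$.

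By curve selection, every $G\in H^0(J_F(d-1))$ is therefore a limit of forms vanishing on $Z(F_i)$. By (A2), every limit of the schemes $Z(F_i)$ lies in $Z(F)$. Limits of real points are real, which proves the first statement. Together with (A1), it shows that $A(F)$ is lower semicontinuous in $F$. Michael's selection theorem now gives $w$. \hfill$\Box$

\subsection{Admissible functions and their symbols}
Let $\Omega\subset V_d$ be an open semialgebraic $\R^*$-invariant set of reduced forms. Its {\em chambers} are the components of $(\Omega\setminus\Sigma)/\R^*$.

\begin{definition}\rm
A chamber is {\em unstable} if it contains a sequence of curves that converges in $\Omega$ and has ovals shrinking to a point. A $\Z_2$-valued function $\varphi$ on the set of chambers is {\em admissible} if it vanishes on the unstable ones. Its {\em support} $X\subset\Omega$ is the closure of the set of forms on which $\varphi=1$. For a nodal curve $F\in\Omega$, the {\em symbol} $\sigma_\varphi(F)$ is the sum of the values of $\varphi$ over all smoothings of the real nodes of $F$.
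\end{definition}

For example, let $\Omega_P$ consist of the reduced curves missing $P$. Any function on its chambers that vanishes outside the marked classes is admissible.

We need the local components of the complements of the discriminants of $A_2,A_3,D_4$. They are determined by the topology of the perturbed curve \cite[Theorem 2]{Vs}. So an {\em oval-free} component is determined by the way the ends of the curve are paired. The nodal perturbations preserving $\delta$ have the following smoothings.
\begin{itemize}
\item[(L1)] For a cusp, a tacnode with imaginary branches, or a triple point with one real branch, there is one oval-free component. Every such perturbation has exactly one oval-free smoothing.
\item[(L2)] For a tacnode with real branches there are two oval-free components $B_0,B_1$. With two imaginary nodes we get $B_0$. With two real nodes we get $B_0,B_1,B_1$ and one smoothing with an oval.
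\item[(L3)] For three real branches there are five oval-free components: $M,M'$, which pair neighbouring ends, and $Q_1,Q_2,Q_3$, which consist of three parallel arcs. The perturbation has a small triangle. Encode its smoothings by $\{0,1\}^3$ so that $000$ turns the triangle into an oval. The codes with one $1$ give $M$, the code with a single $0$ in place $i$ gives $Q_i$, and $111$ gives $M'$. For the opposite triangle, $M$ and $M'$ are exchanged.
\end{itemize}

\begin{lemma}\label{inv}
Consider a connected open set of tuples of nonsingular curves, or of birationally parametrized rational curves, whose unions lie in $\Omega$. If $\varphi$ is admissible, then $\sigma_\varphi$ takes the same value on all the nodal unions.
\end{lemma}

\noindent{\it Proof.}
Both families of forms have constant $\delta$ and dimension $h^0(J_F(d))$. By Lemma \ref{excess}, a generic path contains finitely many non-nodal curves, all with $\varepsilon=1$. Near such a curve, $\varphi$ vanishes on the local components with ovals. In each of (L1)--(L3), the sum modulo $2$ of the oval-free smoothings does not depend on the perturbation. \hfill$\Box$

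\subsection{Flexibility of supports}
A vector is {\em tangent} to $X$ at $F$ if it is a limit of vectors $c_i(F_i-F)$, where $c_i>0$, $F_i\in X$, $F_i\to F$. We use Nagumo's theorem \cite{Au}: a continuous vector field that is everywhere tangent to a locally closed set has, from each point of this set, a forward trajectory lying in it for some time.

\begin{proposition}\label{flex}
Let $X$ be the support of an admissible function. For every $F\in X$, all vectors of $A(F)$ are tangent to $X$ at $F$.
\end{proposition}

\noindent{\it Proof.}
Stratify $\Omega$ so that the types of singularities are constant along strata. We use descending induction on the dimension of the stratum $S$ containing $F$.

Suppose first that $\varepsilon(F)\le1$ and all singular points are real. By Lemma \ref{excess}$(b)$, near $F$ the set $X$ contains the product of a smooth factor and the closures of some oval-free local components. A vector of $A(F)$ has zero projection to the deformation space of each node. In the quasihomogeneous deformation of $A_2$, $A_3$ or $D_4$ it projects to the axis of the parameter $\kappa$ of lowest weight. Every oval-free component meets the hyperplane $\kappa=0$. Indeed, it is obtained by adding a constant to the normal form, except for the $Q_i$, which are obtained by adding linear functions to ${\rm Re}\,(x+iy)^3$. So it contains points with either sign of $\kappa$. Their orbits under quasihomogeneous dilations are tangent to the two halves of the $\kappa$-axis, as required.

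In all other cases $\dim S\le\dim A(F)-2$, by Lemma \ref{excess}$(c)$ and (A1). Let $v_0\in A(F)$. There are then a smooth function $h$ near $F$, vanishing on $S$, and a vector $v_1\in A(F)$ with $dh(v_0)=0$ and $dh(v_1)=1$. Extend $v_0,v_1$ to fields $w_0,w_1$ by Lemma \ref{lsc}, and put
$$w=w_0-\frac{dh(w_0)}{dh(w_1)}\,w_1 .$$
By induction, $w$ is tangent to $X\setminus S$ near $F$. Since $X$ is the closure of an open set, there are points $F_i\in X$ tending to $F$ with $h(F_i)\ne0$. Their trajectories in $X$ preserve $h$, so they never reach $S$ and exist for a uniform time. A limit of these trajectories lies in $X$ and leaves $F$ with velocity $v_0$. \hfill$\Box$

\begin{corollary}\label{lift}
Let $\pi:V_d\to E$ be linear, $F\in X$, and $\pi(A(F))=E$. Then $\pi|_X$ is open at $F$. If $g$ is a smooth path in $E$ with $g(0)=\pi(F)$ and $g'(0)=\pi(v)$, $v\in A(F)$, then an initial part of $g$ lifts to a $C^1$ path in $X$ leaving $F$ with velocity $v$.
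\end{corollary}

\noindent{\it Proof.}
By Lemma \ref{lsc}, $\pi$ has a right inverse $E\to A(F')$ depending continuously on $F'$ near $F$. Use it to construct fields with the required projections, and apply Nagumo's theorem. \hfill$\Box$\medskip

If $v$ can always be chosen subject to a continuous positive bound, these short lifts can be joined into one that obeys twice this bound. It continues as long as it stays in a compact subset of $\Omega$.

\section{Degeneration to unions of lines}

\begin{proposition}\label{lines}
The closure of any marked class $U$ with non-empty real part contains a nodal union of $d$ real lines missing $P$.
\end{proposition}

A curve of $U$ meets some axis, since each of its ovals surrounds a point of $P$. By symmetry, let this axis be $ab$.

\subsection{A line with $d$ real intersection points}
In this subsection $(t,u)$ are affine coordinates, and $T(t,u)$ is a square-free form of degree $d$ divisible by $t$. We consider polynomials $F=T+F_1+\dots+F_d$, where $F_k$ is homogeneous of degree $d-k$. All of them are reduced and nonsingular at infinity.

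\begin{lemma}\label{third}
There is a constant $C$ with the following property. Let all $\|F_k\|\le1$, let $F(0,u)$ have degree $d-1$ and simple roots, and let $u_0$ be a complex root with $|u_0|\le1$. Then there is a complex polynomial $v$ of degree at most $d-1$ that vanishes on $Z(F)$ and satisfies $v(0,u)=F(0,u)/(u-u_0)$ and $\|v\|\le C$.
\end{lemma}

\noindent{\it Proof.}
Take a differential $\alpha$ on the normalization with residue $1$ at $(0,u_0)$, with at most simple poles there and at the points at infinity, and with no other poles. Then $t\alpha=v\,dt/F_u$, where $v$ has degree at most $d-1$ and vanishes on $Z(F)$. The residues give the required values of $v$ at the $d-1$ roots of $F(0,u)$. On the branch with a vertical asymptote $t$ is bounded, so $t\alpha$ has at most a simple pole. Hence $v$ has no term $u^{d-1}$, and $v(0,u)$ is as stated.

By curve selection, it suffices to bound $v$ along an analytic arc $(F_s,u_0(s))$ as $s\to0$. Choose the family $\mathcal D$ from the proof of Lemma \ref{lsc} so that the root and the points at infinity extend to disjoint sections $p,p_1,\dots,p_d$ through smooth points of the fibres. Every connected component of $D_0$ contains some $p_i$, so $H^1(D_0,\omega(\sum p_i))=0$. Thus $\omega(p+\sum p_i)$ has a section $\alpha$ on $\mathcal D$ with residue $1$ along $p$. Now apply $(*)$ to $t\alpha$. \hfill$\Box$

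\begin{lemma}\label{total}
Some curve of $U$ meets $ab$ in $d$ distinct real points.
\end{lemma}

\noindent{\it Proof.}
Take a generic curve of $U$ with both real and imaginary points on $ab$. We shall add two real points. Take the line through $c$ and one of the real points as the line at infinity, and let $ab=\{t=0\}$. Then $F$ has the above form, and after a shift of $u$,
$$F(0,u)=(u^2+\eta^2)f(u),\qquad \deg f=d-3,$$
where $i\eta$ is a root with the largest imaginary part. Let $X$ be the closure of $U$ in $\Omega_P$, and let $\pi$ be the restriction to the union of $ab$ and the line at infinity. We lift two paths to $X$, keeping $T$ fixed. Along both, the curves miss $P$ and have no real singular points on these two lines. So $\pi$ is surjective on $A(F)$ by (A1).

{\it First path.} Keep $f$ fixed and let $\eta\to\infty$. Put $R=\max_k(\eta,\|F_k\|^{1/k})$. Apply Lemma \ref{third} to $R^{-d}F(Rt,Ru)$, and note that
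$$2\eta f=2\,{\rm Im}\,\frac{F(0,u)}{u-i\eta}.$$
We obtain a lifting velocity whose part of degree $d-k$ is $O(R^{k-1})$. So $R$ grows with bounded speed, the lift exists for all $\eta$, and $R=O(\eta)$. Rescale the coordinates by $\eta$. We get polynomials in a fixed bounded set with
$$F(0,u)=(1+u^2)f_\eta(u),\qquad f_\eta(u)=\eta^{2-d}f(\eta u)\to0 .$$
In these coordinates $a$, $b$ and the roots of $f_\eta$ tend to the origin.

{\it Second path.} Fix a large $\eta$ and put $F(0,u)=(1+su^2)f_\eta(u)$, where $s$ goes from $1$ to $-s_0$. We work in the closed $1$-neighbourhood of the above bounded set. The singular points of its members lie in a bounded region. Choose $s_0>0$, independent of $\eta$, so that $q=1+su^2\ge1/2$ at the real points of this region.

Write $F=qf_\eta+tG$. By (A1), there is a polynomial $H$ of degree at most $d-2$ with $qH=u^2G$ on $Z_\R(F)$. Put $v=u^2f_\eta+tH$. Then $qv=u^2F=0$ on $Z_\R(F)$, so $v\in A(F)$ is a lifting velocity.

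We claim that $H$ can be chosen uniformly small as $\eta\to\infty$. Otherwise take a sequence of counterexamples for which $s$, $F$ and $Z_\R(F)$ converge. The limit polynomial is $tG_\infty$, and $G_\infty$ lies in its conductor. By Lemma \ref{lsc}, $G_\infty$ vanishes on the limit scheme, and this scheme imposes independent conditions in degree $d-2$. So we can take $H\to0$, a contradiction.

Hence for large $\eta$ the lift stays in our neighbourhood and reaches $s=-s_0$. Its endpoint has two more real points on $ab$, all of them simple. So do the nearby curves of $U$. \hfill$\Box$

\subsection{Splitting}
Now choose affine coordinates $(t,u)$ in which $ac$ is the line at infinity, $a$ is the vertical direction, $c$ is the horizontal direction, and $ab=\{t=0\}$. We normalize polynomials to be monic in $u$. For a polynomial $F$ of degree $e$, let $\alpha_i$ and $\beta_i$ be the roots of $F(0,u)$ and $F(1,u)$, and let $\gamma_i$ be the slopes of its points at infinity. The sum of the roots of $F(t,\cdot)$ is linear in $t$, so
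\begin{equation}\label{men}
\sum\beta_i-\sum\alpha_i=\sum\gamma_i .
\end{equation}

Choose $e$ disjoint bounded open intervals, missing $b$, on each of the lines $t=0$ and $t=1$. Let $\Omega$ consist of the curves of degree $e$ that miss $a$ and $c$ and meet all these intervals. Call an admissible function on $\Omega$ a {\em strip function} if $F(t,\cdot)$ has only real roots for all $F$ in its support $X$ and all $t\in[0,1]$.

The sum of the squares of the roots of $F(t,\cdot)$ is a quadratic polynomial in $t$ with leading coefficient $\Lambda=\sum\gamma_i^2$. It is determined by the data $\rho(F)=(\alpha,\beta,\gamma)$. On $X$ it bounds the roots for $t\in[0,1]$, and it is non-negative at $t=1/2$. Therefore
\begin{equation}\label{proper}
F\in X\mbox{ is bounded if $\rho(F)$ is,}\qquad \Lambda\le2\sum(\alpha_i^2+\beta_i^2)\ \mbox{ on }X .
\end{equation}

\begin{lemma}\label{split}
If $\varphi\ne0$ is a strip function and $e\ge3$, then $\sigma_\varphi=1$ on some nodal union of two nonsingular real curves.
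\end{lemma}

\noindent{\it Proof.}
Let $\Gamma$ be the manifold of data satisfying (\ref{men}), with $\alpha_i,\beta_i$ in the chosen intervals and with a conjugation invariant set of distinct nonzero $\gamma_i$. It has dimension $3e-1$. The data are equivalent to the restriction of $F$ to the cubic $B$ formed by the lines $t=0$, $t=1$ and the line at infinity. The set $Y=\rho(X)\cap\Gamma$ is non-empty, and closed in $\Gamma$ by (\ref{proper}).

By (A1) and Corollary \ref{lift}, $\rho|_X$ is open at every irreducible curve with data in $\Gamma$. All components of a curve of $\Omega$ are real, as they have smooth real points. So a reducible curve satisfies one of finitely many partial relations (\ref{men}), which locally define hyperplanes in $\Gamma$. Since $X$ is the closure of an open set, $Y$ is a union of closures of regions cut out by these hyperplanes.

{\it Step 1: $Y$ is not a union of components of $\Gamma$.} Suppose it is. If a point of $Y$ has imaginary slopes, or real slopes of both signs, we can fix $\alpha,\beta$ and move two slopes or conjugate pairs in opposite real directions within $\Gamma$. Here we use $e\ge3$. Then $\Lambda\to+\infty$, contradicting (\ref{proper}). So at each point of $Y$ the slopes are real and of one sign, and by density all curves of $X$ have real slopes.

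Fix generic $\alpha,\beta$ and contract the slopes to their mean. In the limit we get $F\in X$ with equal slopes. It minimizes $\Lambda$ among the curves of $X$ with these $\alpha,\beta$. As $\alpha,\beta$ are generic, $F$ is not a union of parallel lines, so it has an irreducible factor $F'$ of degree $k\ge2$. By (A2), there is a real $H\in H^0(J_{F'}(k-2))$ with $H(a)\ne0$. The vector $t(t-1)HF/F'\in A(F)$ preserves $\alpha,\beta$ and changes $\Lambda$ to first order. The restriction of $A(F)$ to the two lines $t=0,1$ is surjective by (A1). So the map $(\alpha,\beta,\Lambda)$ is open on $X$ at $F$, contradicting minimality.

{\it Step 2: a nodal reducible curve.} Take a point of $Y$ outside the hyperplanes. Its fibre in $X$ is compact and consists of irreducible curves. Minimize $F_t(0,\alpha_1)$ on this fibre. If the minimizing curve had positive geometric genus, some real $H\in H^0(J_F(e-3))$ would be nonzero at $(0,\alpha_1)$, because the canonical system has no base points. The vector $BH\in A(F)$ and Corollary \ref{lift} would then contradict minimality. So the fibre contains a rational curve.

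By Step 1, there is an open piece of one hyperplane along which $Y$ lies on exactly one side. Passing to the limit, over a generic point of this piece we find $F\in X$ with rational components. It is reducible, since $\rho|_X$ is not open there. The piece has dimension $3e-2$. Unions of $k$ rational curves form families of dimension $3e-k$ with nodal generic members. Hence $F$ is nodal and has exactly two components $C_1,C_2$.

{\it Step 3: the symbol.} Let $h$ be the difference of the two sides of (\ref{men}) for $C_1$. It extends to a smooth function of the data near $\rho(F)$, and is a local equation of our hyperplane. We may assume $h\ge0$ on $X$ near $F$. By Noether's theorem, the forms vanishing on $C_1\cap C_2$ are tangent to the set of reducible curves, on which $h=0$. Hence
$$dh(G)=\sum_{p\in C_1\cap C_2}c_p\,G(p).$$
This functional is nonzero and vanishes on $B\cdot V_{e-3}$, and $B(p)\ne0$ for all $p$. By the Cayley--Bacharach theorem, the points of $C_1\cap C_2$ satisfy just one relation in degree $e-3$, and it involves all of them. Thus all $c_p\ne0$.

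The critical values near the nodes are part of a coordinate system at $F$, and there $X$ is a union of orthants in the coordinates of the real nodes. The inequality $h\ge0$ therefore forces all points of $C_1\cap C_2$ to be real, and prescribes the smoothing at each of them. Choose an orthant of $X$ and smooth the nodes of $C_1$ and of $C_2$ accordingly, keeping their intersections. Exactly one smoothing of the resulting union has $\varphi=1$. \hfill$\Box$

\subsection{Proof of Proposition \ref{lines}}
Take a curve $F\in U$ from Lemma \ref{total}. Rescale $t$ so that $F(t,\cdot)$ has $d$ simple real roots for $t\in[0,1]$. Choose $\Omega\ni F$ as above, and let $\varphi$ be the indicator of the chamber of $F$. This chamber lies in $U$, and all its curves have $d$ disjoint arcs crossing the strip $0\le t\le1$. So $\varphi$ is a strip function.

Among the nodal unions of nonsingular real curves with $\sigma_\varphi=1$, choose $C_1\cup\dots\cup C_k$ with the largest $k$. For a generic curve $C$ using the same intervals as $C_1$, put
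$$\varphi_1(C)=\sigma_\varphi(C\cup C_2\cup\dots\cup C_k).$$
By Lemma \ref{inv}, this is a function of the chamber of $C$, and it does not change under small shifts of the other components. It is admissible: if an oval of $C$ shrinks to a point, shift the other components off this point, and then all smoothings of the union have a shrinking oval. So $\varphi_1$ is a strip function. By Lemma \ref{split} and the maximality of $k$, all $C_i$ are lines or conics.

Let $C_1=\{G=0\}$ be a conic, in general position, and consider the pencil $G+\mu\,t(t-1)$. By (\ref{proper}), $\varphi_1=0$ for $\mu\ll0$. By the maximality of $k$, $\varphi_1$ does not jump at the pairs of lines in this pencil. So it jumps only at the conic through $c$, and $\varphi_1=1$ for all $\mu\gg0$. We can thus replace the conics one by one by ellipses $E_1,\dots,E_m$ with parameters $1\ll\mu_1\ll\dots\ll\mu_m$. The resulting union lies in $\overline U$.

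The ellipse $E_m$ is close to the pair of lines $t(t-1)=0$. Choose two parallel tangents of $E_m$, close to these lines but not vertical, such that $b$ lies between them only if it lies inside $E_m$. (If $b$ is outside, use the tangent at the point of $E_m\cap\{t=0\}$ nearest to $b$.) Expand $E_m$ to this pair of tangents within the pencil they span. The moving conic misses $P$ and stays transversal to the other ellipses. In general position, the only events are triple points and births of pairs of real intersections with lines. By (L2) and (L3), every oval-free local component is adjacent to the curve obtained after such an event. So the union stays in $\overline U$. Repeat this with $E_{m-1},\dots,E_1$. \hfill$\Box$

\section{Proof of Proposition \ref{upper}}\label{proofupper}

Let $\Phi_d$ be the space of $\Z_2$-valued functions on the marked classes of degree $d$ with non-empty real part, extended by zero to the other chambers of $\Omega_P$. We have to estimate $\dim\Phi_d$.

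\subsection{Reduction to rational curves}

\begin{lemma}\label{rat}
If $\varphi\in\Phi_d$ is nonzero, then $\sigma_\varphi=1$ on some irreducible nodal rational curve with a real parametrization.
\end{lemma}

\noindent{\it Proof.}
Take a nodal union of $d$ real lines missing $P$, and regard its nodes as the edges of the complete graph on the set of lines. For a set $S$ of nodes with chosen smoothings, let $\sigma(S)$ be the symbol of the curve in which only these nodes are smoothed. By Proposition \ref{lines}, $\sigma(S)=1$ for some lines and some $S$. Choose such an example with the least $|S|$. For sets of this size, $\sigma(S)$ does not depend on the chosen smoothings, since the two choices at a node add up to a symbol with smaller $S$.

In the situation (L3), let $e_I$ be the sum modulo $2$ of the oval-free smoothings with zeros in the places $I$. Let $e'_I$ be the same sum for the opposite triangle. Then
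$$e_{123}=0,\quad e_{ij}=M,\quad e'_{ij}=M',\quad e_i=e'_i=Q_i,\quad e_\emptyset=e'_\emptyset,$$
$$M+M'=e_\emptyset+e_1+e_2+e_3 .$$
By the minimality of $|S|$, it follows that $\sigma(S)$ does not change when the lines move without meeting $P$.

Any three of the lines can be made concurrent by such a motion. Indeed, each line misses only one of the four triangles, and can be moved to pass through any interior point of the others. The relations above therefore apply to any three lines $i,j,k$. So $S$ does not contain all of $ij,jk,ik$. If it contains $ij$ and $jk$, we may replace $jk$ by $ik$ without changing $\sigma(S)$. Such replacements would shorten any cycle to a triangle. Hence $S$ is a forest.

If $S$ is not a spanning tree, add an edge joining two of its trees; one of the two smoothings of this node keeps the symbol equal to $1$. Smoothing the nodes of a spanning tree gives the required rational curve. \hfill$\Box$

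\subsection{The algebra of itineraries}\label{algebra}
A {\em path} is a starting triangle $v$ together with a word in the letters $x,y,z$ recording crossings of the axes. Paths are multiplied by concatenation, the product being zero if the ends do not match. Let $\mathfrak A$ be the algebra of paths over $\Z_2[q_x,q_y,q_z,\ell_0,\ell_x,\ell_y,\ell_z]$ with the relations
\begin{equation}\label{rel}
xx=q_x,\qquad xyz+zyx=\ell_{v+y}
\end{equation}
at each starting triangle $v$, together with those obtained by permuting $x,y,z$. Note that the closed path $xyz$ from $v$ misses the triangle $v+y$. The algebra is graded by the numbers of the three letters, with $\deg\ell_v=(1,1,1)$, $\deg q_x=(2,0,0)$, and so on.

Let $\mathfrak T$ be the quotient of the submodule of $\mathfrak A$ spanned by closed paths by the following relations: a closed path equals its cyclic shifts and its reverse, and the empty paths are zero. Let $\mathfrak T_d$ be its part of degree $(d,d,d)$.

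\begin{lemma}\label{dual}
$\dim\Phi_d\le\dim\mathfrak T_d$.
\end{lemma}

\noindent{\it Proof.}
Let $\varphi\in\Phi_d$. Consider a monomial $q^m\ell^nW$ of degree $(d,d,d)$, where $W$ is a closed path, and put $e=d-|n|$. If $e=0$, assign the value $0$ to it. Otherwise take $n_v$ lines of each class $\ell_v$ and a rational curve of degree $e$ with itinerary $W$. The latter is given by three real binary forms whose real roots are simple, distinct, and ordered as the letters of $W$, and whose signs at the starting point are prescribed. Assign to the monomial the symbol $\sigma_\varphi$ of a generic such union.

These parametrizations form a connected set. Imaginary common roots of two of the forms, coinciding lines, and multiple covers occur in real codimension at least two, except for double covers of lines when $e=2$. This last wall can be ignored, since the same conics occur on both its sides. So the value is well defined by Lemma \ref{inv}. It is invariant under shifts and reversal. It respects $xx=q_x$, because two neighbouring real roots of one form can become imaginary without the curve meeting $P$. If $W$ is empty, the real branch can be made small and disjoint from the lines. Then every smoothing has an oval surrounding no point of $P$, and the value is $0$.

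Finally, let one of the lines, of class $\ell_{v+y}$, cross the rational curve at the starting point of $W$, in the triangle $v$. The two smoothings of this node alone are rational curves with itineraries $Wxyz$ and $Wzyx$. This gives the second relation (\ref{rel}); for $e=0$ it holds by reversal. We have obtained a linear map $\Phi_d\to\mathfrak T_d^*$. It is injective by Lemma \ref{rat}. \hfill$\Box$\medskip

It remains to find a spanning set of $\mathfrak T_d$. Put $\zeta_c=xyxy+yxyx\in\mathfrak A$, summed over the starting triangles, and define $\zeta_a,\zeta_b$ by symmetry.

{\it The elements $\zeta_p$ are central.} We have $\zeta_c=g^2$, where $g=xy+yx$ commutes with $x$ and $y$. At the triangle $v$, the element $k=gz+zg$ equals $\ell_{v+x}+\ell_{v+y}$. This expression is invariant under $v\mapsto v+z$, so $k$ commutes with $g$. Thus $g^2z+zg^2=gk+kg=0$.

Each $\zeta_p$ is a sum of paths and their reverses. It follows that $\mathfrak T$ is a graded module over the polynomial ring in all $q$, $\ell$ and $\zeta$.

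{\it This module is generated by seven loops}, namely the four lines and $xyxy$, $yzyz$, $zxzx$. To see this, put all $q,\ell,\zeta$ equal to zero. A cyclic word with two equal neighbouring letters then vanishes, and any two letters at distance two can be exchanged. In a word of odd length, all permutations of the letters are thus possible. So a nonzero closed word of odd length has three distinct letters and is a line.

In a nonzero word of even length, no letter occurs in places of both parities. Up to symmetry, the word equals $(xy)^i(xz)^j$, where $i,j$ are even because the path is closed. If it is longer than four, we may assume that it begins with $xyxy\,x=yxyx\,x=0$. This proves the claim.

{\it The module is spanned by monomials.} Let $g,h$ be two of the seven variables $\ell_v,\zeta_p$, and let $W_g,W_h$ be the corresponding loops. Each visits at least three triangles, so they can be started in a common one. There $g=W_g+W_g^{-1}$ and $h=W_h+W_h^{-1}$, where $W^{-1}$ is the reversed path. In $\mathfrak T$ we get
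$$gW_h=W_gW_h+W_g^{-1}W_h=W_gW_h+W_gW_h^{-1}=hW_g .$$
Hence every non-constant monomial $\ell^n\zeta^r$ defines an element $\langle\ell^n\zeta^r\rangle\in\mathfrak T$, obtained by replacing any one of its factors by its loop. These elements span $\mathfrak T$ over $\Z_2[q_x,q_y,q_z]$.

{\it One more relation.} Consider the closed path
$$W=(yxz)(xyz)\,y\,(zyx)\,zx$$
from the triangle $0$, and calculate modulo all $q$ and $\zeta$. Apply (\ref{rel}) to the block $xyz$, then to the block $zyx$, and then to the second block of the remaining word $(yxz)(yzx)$. Each time, the reversed block creates two equal neighbouring letters. Thus $W=\ell_y\ell_0\ell_z\cdot yxz=\langle\ell_0\ell_x\ell_y\ell_z\rangle$. On the other hand, $W$ contains $yzyz\,y=zyzy\,y=0$.

By homogeneity, $\langle\ell_0\ell_x\ell_y\ell_z\rangle$ is therefore a combination of monomials with fewer than four factors $\ell$. By induction on $|n|$, only the monomials with $\min n_v=0$ are needed. Such a monomial has a multiple of degree $(d,d,d)$ by a monomial in the $q$'s exactly when (\ref{bez}) holds, and this multiple is unique. With Lemma \ref{dual}, this proves Proposition \ref{upper}. \hfill$\Box$

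\section{Realization of multicurves}\label{real}

First we realize $\lambda(n,0)$ by a curve of degree $|n|$ in normal position, adding one line at a time. Choose the next line, of the required class $\ell_v$, very close to an axis. In each triangle it meets each arc of the previous curve at most once. At each of these nodes take the smoothing that turns the two crossing arcs into two normal arcs. This is possible by Lemma \ref{excess}$(b)$. The result is the usual sum of normal curves: it is normal, and the weights add.

Now let (\ref{bez}) hold and put $k=(d-|n|)/2$, so that $k\ge r_p+r_q$ for $p\ne q$. Take the sum of the squares of all monomials of degree $k$ vanishing to order at least $r_p$ at each $p\in P$. This form has no real zeros outside $P$, and its lowest part at $p$ is positive definite of degree $2r_p$. Add to it
$$\sum_{j=1}^{r_c}(-1)^j\epsilon_j\,(x^2+y^2)^{r_c-j}z^{2k-2r_c+2j},\qquad 1\gg\epsilon_1\gg\epsilon_2\gg\dots>0 .$$
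This creates a small nest of $r_c$ ovals around $c$ and does not change the lowest parts at $a$ and $b$. Do the same at $a$ and $b$. The product of the resulting form and the curve of degree $|n|$ realizes $\lambda(n,r)$ in degree $d$. Theorem \ref{marked} is proved. \hfill$\Box$

\section{Proof of Theorems \ref{main} and \ref{count}}\label{last}

\subsection{Standard classes}
Suppose first that a curve has at most one empty oval. Choose coordinates so that the triangle $0$ is tiny, misses the curve, and lies in the empty oval if there is one. The corner numbers in this triangle vanish, so $r=0$ and only $n_0$ can be nonzero. The curve has $\lfloor n_0/2\rfloor$ ovals. Thus $n_0$ is determined by the real scheme, and $n_0\le d$. By Theorem \ref{marked}, the curve is rigidly isotopic to a standard one.

Now take any marked curve with $|n|+2|r|\le d$. By Theorem \ref{marked}, we may replace it by the product of a curve $C$ of degree $|n|$ realizing $\lambda(n,0)$, of $r_p$ tiny circles around each $p$, and of a positive form. Each oval of $C$ surrounds at least two points of $P$, so $C$ has at most one empty oval. Deform $C$ into a standard curve, carrying the tiny circles along in its complement. The product becomes standard.

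\subsection{Locked classes}
Let $|n|+2|r|>d$. By (\ref{bez}) all $r_p$ are positive, so the curve has three empty ovals, one around each point of $P$. Consider any rigid isotopy $C_s$ of this curve, and let $a_s,b_s,c_s$ move continuously inside these ovals in any way.

Suppose that these points first become collinear at $s=s_0$. For $s<s_0$, the multicurve relative to them remains $\lambda(n,r)$. For $s$ close to $s_0$, the line $a_sb_s$ passes through the interior of the empty oval around $c_s$. So it meets the $r_c$ ovals of class $\zeta_c$ in at least $2r_c$ points, and the rest of the curve in at least $|n|+2r_a+2r_b$ points. This contradicts B\'ezout's theorem.

Thus no curve of the class has a line through the interiors of its three empty ovals. The class is not standard, since a standard class contains a curve made of circles with collinear centres. Moreover, every rigid isotopy becomes an isotopy of marked curves after composition with a path in $PGL_3(\R)$. The stabilizer of the set $P$ in this connected group has component group $S_4$. Hence two such marked curves are rigidly isotopic exactly when their pairs $(n,r)$ lie in one $S_4$-orbit. Theorem \ref{main} is proved. \hfill$\Box$

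\subsection{Counting}
A locked curve consists of a pseudo-line and three empty ovals exactly when $r=(1,1,1)$ and $\lambda(n,0)$ is a single pseudo-line. Then $|n|=d-4$. By Proposition \ref{scheme}, the condition on $\lambda(n,0)$ means that repeatedly subtracting the smallest of the three entries from the other two leads to a permutation of $(1,0,0)$. Reversing this process gives the triples counted by $\nu$. For $d\ge7$ there is also one standard class, so $N(d)=1+\nu(d-4)$.

Up to a bounded factor, $\sum_{m\le D}\nu(m)$ is the number of one-sided simple closed curves in $\R P^2\setminus P$ with $|n|\le D$. Fix a hyperbolic metric of finite area on this surface. Simple closed geodesics stay in a compact set, so their lengths are comparable to their total weights $3|n|$. By Magee's theorem \cite[Theorem 2]{Mag}, which builds on \cite{HN} and \cite{GMR}, the number of one-sided simple closed geodesics of length at most $L$ is asymptotic to $cL^\beta$ with $c>0$. This proves Theorem \ref{count}. \hfill$\Box$

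\section{A problem}

Is there an analogue of Theorem \ref{count} for caustics? That is, can Morse polynomials of degree $d$ in two variables, with non-degenerate principal parts and a bounded number of real critical points, form unboundedly many isotopy classes as $d$ grows?

\end{document}
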